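# Phase transitions and uncountably many equilibrium states for mixing piecewise linear expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a mixing interval map with three increasing affine branches of equal slope which has an isolated ergodic measure of zero entropy. This measure lifts to no inducing scheme, is not a limit of periodic measures, and is the unique equilibrium state of a polynomial potential. This disproves a conjecture of Buzzi (2004) and answers the Hofbauer–Raith problem (1998) negatively. The same map violates the large deviation principle. For a second such map, a step function has a continuum of ergodic equilibrium states. This yields a mixing, piecewise affine, uniformly expanding planar map with a continuum of ergodic measures of maximal entropy. In the positive direction, for every transitive piecewise monotone map with $N$ branches, all but at most $2N$ ergodic measures are limits of periodic measures.

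## 1. Introduction

An *equilibrium state* of a potential $\varphi$ is an invariant probability measure attaining
$$P(\varphi)=\sup_\nu\Big(h(\nu)+\int\varphi\,d\nu\Big).$$
Inducing schemes give uniqueness of equilibrium states among the measures that lift to the scheme. Building on work of Hofbauer [H1], Keller [Ke], Bruin and Buzzi, the paper of Pesin, Senti and Zhang [PSZ] shows that ergodic measures of large entropy which charge the base lift to suitable schemes. On the interval, positive entropy suffices. The underlying question is whether the remaining measures can be ignored. For transitive piecewise monotone interval maps of positive entropy, it has taken two precise forms.

**Buzzi's conjecture.** *Every potential that is Hölder in the natural coding satisfies $P(\varphi)>\sup_\nu\int\varphi\,d\nu$.*

This gap is the standard hypothesis for finiteness and uniqueness of equilibrium states [DKU, B1, BS]. Buzzi [B2] proved it for continuous maps and conjectured it in general; see [CC, §1]. It holds for $\beta$-shifts [CT] and their factors [CC]. An analogue holds for weakly hyperbolic smooth maps [LR].

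**The Hofbauer–Raith problem** [HR]. *Is every ergodic measure a weak\* limit of periodic measures?*

The answer is yes for continuous maps [Bl], monotone mod one maps [H2], maps with two branches [HR], and generalized $(\alpha,\beta)$-transformations [SY]. It is also yes for measures of positive entropy [T]. Density of periodic measures is the key input for the large deviation principles of [CY, SY]. For topologically exact smooth maps with non-flat critical points, that principle always holds [CRT].

We show that both statements fail, already for piecewise linear maps.

A *three-branch map* is a map $f$ of a compact interval $I$, divided into three subintervals, on each of which $f(z)=\beta z+\text{const}$, with the same $\beta>2$. It is *exact* if, for every nondegenerate interval $K$, we have $f^n(K)\supset\operatorname{int}I$ for all large $n$.

An *inducing scheme* is a countable family of disjoint Borel sets $K$, with union $W$, and positive integers $\tau(K)$ such that $f^{\tau(K)}(K)=W$. We require each $f^i(K)$, $0\le i<\tau(K)$, to lie in one branch and avoid the discontinuities. These properties follow from conditions (H1) and (C) of [PSZ]. A measure *lifts* if it is proportional to $\sum_K\sum_{i<\tau(K)}f^i_*(\tilde\nu|_K)$ for some probability $\tilde\nu$ invariant under the induced map.

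Write $S_n\psi=\sum_{i<n}\psi\circ f^i$.

**Theorem A.** *There are an exact three-branch map, a non-atomic ergodic measure $\mu$ of zero entropy, and a polynomial $\psi$ with the following properties.*

1. *We have $\sup\{\int\psi\,d\nu:\nu\text{ ergodic},\ \nu\ne\mu\}<\int\psi\,d\mu$. In particular, $\mu$ is not a limit of periodic measures.*
2. *There is $t_c>0$ such that $\mu$ is the unique equilibrium state of $t\psi$ for all $t>t_c$. At $t=t_c$, both $\mu$ and an ergodic measure of positive entropy are equilibrium states, and $t\mapsto P(t\psi)$ is not differentiable.*
3. *The measure $\mu$ lifts to no inducing scheme.*
4. *Under normalized Lebesgue measure, $S_n\psi/n$ satisfies no large deviation principle, whatever the rate function.*

By [HR], three is the least number of branches for which density of periodic measures can fail.

**Theorem B.** *There are an exact three-branch map, a cylinder interval $J$, and $t_0>0$ such that, for every $t\ge t_0$, the potential $t\mathbf 1_J$ has a continuum of ergodic equilibrium states.*

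Piecewise affine surface homeomorphisms of positive entropy have finitely many ergodic measures of maximal entropy [B3]. For non-invertible maps, finiteness fails for a product with the identity, which is neither transitive nor expanding. For expanding maps, uniqueness is known under strong transitivity and a gap between the entropy and the boundary entropy [BS]; compare condition (P1) of [PSZ]. Mixing and uniform expansion alone do not even give countability.

**Theorem C.** *There are topologically mixing, uniformly expanding maps $F_1,F_2$ of a rectangle, each affine on finitely many subrectangles, such that $F_1$ has a continuum of ergodic measures of maximal entropy, and*
$$\limsup_n\tfrac1n\log\#\operatorname{Fix}(F_2^n)<\sup_\nu h(F_2,\nu).$$

Finally, the Hofbauer–Raith statement is always true up to finitely many exceptions.

**Theorem D.** *Let $f$ be a transitive piecewise monotone interval map with $N$ branches. All but at most $2N$ of its ergodic measures are limits of periodic measures. The same holds for the coding space of every piecewise monotone map with $N$ branches, transitive or not.*

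For continuous $\varphi$, let $P_*(\varphi)$ be the supremum of $h(\nu)+\int\varphi\,d\nu$ over ergodic measures that are periodic or have positive entropy. By Theorem D, at most $2N$ further measures, independent of $\varphi$, are needed to compute $P(\varphi)$. If $P(\varphi)>P_*(\varphi)$, there are at most $2N$ ergodic equilibrium states.

**The idea.** We choose four kneading sequences so that an orbit entering a certain cylinder is eventually forced through a long prescribed word. The orbit can postpone this penalty, but each postponement makes it longer. Periodic orbits must pay, whereas typical orbits of $\mu$ postpone forever. Forced penalties occur in the coded shifts of Conrad and of Climenhaga–Cyr [CC]. Here they are produced by just four lexicographic inequalities.

## 2. A family of subshifts

Order $\{0,1,2\}^{\mathbb N}$ lexicographically. Let $\sigma$ be the shift and $[w]$ the cylinder of a word $w$. Exponents on words denote repetition. Put $e_k=0$ for even $k$ and $e_k=2$ for odd $k$. Start with
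$$H_0=0\,2^{10}\,1,\qquad H_1=2\,0^{10}\,1,\qquad D_0=1\,0^{10}\,1,\qquad D_1=1\,2^{10}\,1.$$
Always write $C_k=D_k1$. For $k\ge1$ define
$$
\begin{aligned}
H_{k+1}&=H_{k-1}C_{k-1}H_k^{M_k}C_k,\\
D_{k+1}&=C_{k-1}D_k\,e_{k+1}1\,R_{k+1},\\
L_k&=H_k^{M_k}C_kC_{k+1}\,e_k1.
\end{aligned}\tag{1}
$$
Here $M_0=M_1=1$. The parameters, to be chosen later, are:

- integers $M_k\ge2$, for $k\ge2$;
- words $R_{k+1}$, each an arbitrary concatenation of words from the list $1,\ 01,\ L_2,\dots,L_{k-1}$.

The word $H_k$ begins with $e_k$, and $D_k$ begins with $1$. The limits $a_k=\lim_nH_{k+2n}$ and $b_k=\lim_nD_{k+2n}$ exist and depend only on the parity of $k$. We call them the *kneading sequences*. For every $k\ge0$,
$$a_k=H_kC_kH_{k+1}^{M_{k+1}}C_{k+1}\cdots,\qquad b_k=C_kD_{k+1}e_k\cdots.\tag{2}$$
Put $x_-=\min(\sigma b_0,\sigma a_1)$ and $x_+=\max(\sigma a_0,\sigma b_1)$, and define the subshift
$$X=\{x:\ \sigma^nx\in[x_-,a_0]\cup[b_0,b_1]\cup[a_1,x_+]\text{ for all }n\ge0\}.$$

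### Admissibility

Call the words $0\,2^{10}$, $1\,0^{10}$, $1\,2^{10}$, $2\,0^{10}$ *markers*. A point of $X$ beginning with one of them must be, respectively,
$$\le a_0,\qquad\ge b_0,\qquad\le b_1,\qquad\ge a_1.$$
Conversely, a sequence that does not begin with $0^{10}$ or $2^{10}$ lies in $X$ if these inequalities hold at all its markers. Indeed, the comparisons with the kneading sequences are automatic at other positions. The bounds $x_\pm$ hold because every maximal run of at least ten zeros or ten twos forms a marker with the preceding letter.

An occurrence of a marker in a finite word is *settled* if, reading from that occurrence, the word differs from the corresponding kneading sequence, and the first difference is in the required direction. It then stays settled in every longer word.

A word is *free* if it ends in $1$, does not begin with $0^{10}$ or $2^{10}$, and has all its markers settled. The words $1$ and $01$ are free. Finite concatenations of free words are free, and infinite ones belong to $X$.

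**Lemma 1.** *For every choice of parameters:*

(a) *All markers in $D_k$ except the initial one are settled, and $D_ke_{k+1}1$ is free.*

(b) *For $1\le j\le M_k$, all markers in $H_k^jC_k$ are settled, except the two that begin the suffixes $H_kC_k$ and $C_k$.*

(c) *The word $L_k$ is free.*

*Consequently the kneading sequences lie in $X$, and no image of one under $\sigma^n$, $n\ge1$, is a kneading sequence.*

*Proof.* All our words are concatenations of the blocks $H_0,H_1,D_0,D_1,1,01,21$. Markers occur exactly at the beginnings of blocks of the first four kinds. Formula (2) gives three rules. The reasons in parentheses are for even $k$; for odd $k$ exchange $0$ and $2$ and reverse the inequalities.

(i) The initial marker of $H_kH_k$ is settled. (The letter after the first $H_k$ is $0<1$.)

(ii) The initial markers of $D_ke_{k+1}$ and $C_ke_{k+1}$ are settled. (The last letter is $2>1$.) Hence so is that of $C_kH_{k+1}$.

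(iii) If $0\le j<M_{k+1}$, the markers beginning $H_k$ and $C_k$ in $H_kC_kH_{k+1}^jC_{k+1}$ are settled. (For the first, $C_{k+1}$ begins with $1<2$. For the second, use (ii) if $j\ge1$, and $D_{k+1}1>D_{k+1}0$ if $j=0$.)

By (ii) and (iii), statement (c) for $k$ follows from (b) for $k$ and (a) for $k+1$.

Statements (a) and (b) are clear for $k=0,1$. Assume them up to $k$. Then $L_2,\dots,L_{k-1}$ are free, so all markers in $R_{k+1}$ are settled. Now (1) and (ii) give (a) for $k+1$.

By (b) for $k-1$ and $k$, and by (ii), only three markers of $H_{k+1}$ can be unsettled: the initial one, and those beginning the suffixes $H_kC_k$ and $C_k$. In $H_{k+1}^jC_{k+1}$, with $j\le M_{k+1}$, rule (iii) settles the last two in every copy of $H_{k+1}$. Rule (i) settles the initial one in every copy but the last. This gives (b) for $k+1$.

Letting $k\to\infty$ shows that every non-initial marker of a kneading sequence satisfies its inequality strictly. The last assertions follow. ∎

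### Forcing

**Lemma 2.** *If $H_kC_ky\in X$, then $y$ begins either with $D_{k+1}$ or with $H_{k+1}^jC_{k+1}$ for some $1\le j\le M_{k+1}$.*

*Proof.* Take $k$ even; the odd case is symmetric. Write $M=M_{k+1}$. The inequalities $H_kC_ky\le a_0$ and $C_ky\ge b_0$ give
$$D_{k+1}0\cdots\ \le\ y\ \le\ H_{k+1}^MC_{k+1}\cdots.$$
So $y$ begins with $1$ or $2$. If it begins with $1$, then also $y\le b_1=D_{k+1}1\cdots$, so $y$ begins with $D_{k+1}$.

If it begins with $2$, then $y\ge a_1=H_{k+1}C_{k+1}\cdots$. Hence $y=H_{k+1}y'$, where
$$C_{k+1}\cdots\ \le\ y'\ \le\ H_{k+1}^{M-1}C_{k+1}\cdots.$$
If $y'$ begins with $1$, then $y'\le b_1=C_{k+1}\cdots$, so $y'$ begins with $C_{k+1}$. Otherwise $y'$ begins with $2$ and $M>1$, and we repeat the argument with $M-1$. ∎

Put $E=H_1C_1$ and $\ell_k=|H_k|$, so $\ell_2=50$. A *stem of order* $n\ge2$ is a word
$$V=E\,H_2^{j_2}C_2\cdots H_{n-1}^{j_{n-1}}C_{n-1},\qquad 1\le j_i\le M_i.$$
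For $n=2$ this is just $E$. An *excursion of order* $n$ is a word $VD_n$ with $V$ such a stem. An *infinite excursion* is a sequence $EH_2^{j_2}C_2H_3^{j_3}C_3\cdots$ with $1\le j_i\le M_i$. Since $|H_i^{j_i}C_i|\le\ell_{i+1}$ and $\ell_{i+1}\ge M_i\ell_i\ge2\ell_i$ for $i\ge2$,
$$\text{there are at most }\ell_n\text{ stems of order }n,\text{ each of length at most }2\ell_n.\tag{3}$$

By Lemma 2, a point of $X\cap[E]$ either begins with a finite excursion or is an infinite excursion. We can therefore *parse* every $x\in X$ from left to right. If the remaining sequence begins with $E$, the next item is that excursion. Otherwise the next item is a single letter.

Let $n_E(w)$ count the occurrences of $E$ in $w$. Consider any of the words $H_k$ ($k\ge2$), $C_k$, $D_k$, $R_k$, $L_k$, or a finite excursion. Every marker $2\,0^{10}$ in it begins a copy of $E$ contained in it, and the word ends in $1$. So a copy of $E$ that starts inside such a word cannot protrude from it. In particular, $n_E$ is additive under concatenation of these words and of $1,01,21$.

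We write $w_n\to\nu$ if $|w_n|\to\infty$ and the frequency of each word $v$ in $w_n$ tends to $\nu[v]$. Subtracting two Birkhoff sums gives the following fact.

> **(G)** Suppose $x$ is generic for $\nu$, $|w_n|\to\infty$, and $w_n$ occurs within the first $K|w_n|$ letters of $x$, with $K$ fixed. Then $w_n\to\nu$.

Call an ergodic measure on $X$ *regular* if the set of infinite excursions has measure zero. In that case almost every point is parsed into finite items.

**Lemma 3.** *If an ergodic measure $\nu$ is not regular, then $h(\nu)=0$ and $H_n\to\nu$. In particular, there is at most one such measure.*

*Proof.* Some infinite excursion is generic for $\nu$. For every $n$ it begins with $VH_n$, where $|V|\le2\ell_n$. So $H_n\to\nu$ by (G). By (3), the set of infinite excursions is covered by at most $\ell_n$ cylinders of length $\ell_n$. This set has positive measure, so $h(\nu)=0$ by the Shannon–McMillan–Breiman theorem. ∎

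## 3. Realization on the interval

**Proposition 4.** *For every choice of parameters there are an exact three-branch map $f:I\to I$, of slope $\beta$, and a nondecreasing Hölder surjection $\pi:X\to I$ with the following properties.*

(a) *After removing countable sets that are null for all invariant measures, $\pi$ is a bijection conjugating $\sigma$ to $f$.*

(b) *The interval $\pi(X\cap[w])$ has length at most $\beta^{-|w|}|I|$. If $w$ is free, its length is at least $\frac12\beta^{-|w|}$.*

*Proof. Choice of slope.* For $|u-\frac12|\le10^{-3}$ and $|d|\le10^{-3}$, put
$$\lambda=\frac u{1+u},\qquad(d_0,d_1,d_2)=(-1,d,1),\qquad\pi(x)=\sum_{n\ge0}d_{x_n}\lambda^n.$$
The first eleven letters of the kneading sequences give
$$\pi(a_0)-\pi(b_0)=2u-1-d+\varepsilon_0,\qquad\pi(b_1)-\pi(a_1)=2u-1+d+\varepsilon_1.$$
The errors are continuous in $(u,d)$ and satisfy $|\varepsilon_i|\le4u\lambda^{10}<10^{-4}$. By Brouwer's theorem, the map
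$$(u,d)\mapsto\Big(\frac12-\frac{\varepsilon_0+\varepsilon_1}4,\ \frac{\varepsilon_0-\varepsilon_1}2\Big)$$
has a fixed point. Use these values and set $\beta=1/\lambda>2$. Then
$$c_0:=\pi(a_0)=\pi(b_0),\qquad c_1:=\pi(b_1)=\pi(a_1)$$
are within $0.01$ of $-\frac12$ and $\frac12$, respectively.

*Monotonicity.* Let $\Delta=\sup\{\pi(x)-\pi(y):x\le y\text{ in }X\}\ge0$. If $x\le y$ have the same first letter, then $\pi(x)-\pi(y)\le\lambda\Delta$. Otherwise, compare $x$ with the kneading sequence at the top of its first-letter cylinder, and $y$ with the one at the bottom of its own. Since $c_0<c_1$, this gives $\pi(x)-\pi(y)\le2\lambda\Delta$. As $2\lambda<1$, we get $\Delta=0$.

*The image is an interval.* A gap of the compact set $\pi(X)$ comes from consecutive points $x<y$ of $X$. They have the same first letter, since the pairs $(a_0,b_0)$ and $(b_1,a_1)$ create no gap. Then $\sigma x<\sigma y$ are also consecutive, and they give a gap $\beta$ times longer. Iterating this is impossible, so $I=\pi(X)$ is an interval.

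Define $f(z)=\beta(z-d_i)$ on the $i$-th of the intervals $[\min I,c_0)$, $[c_0,c_1)$, $[c_1,\max I]$, for $i=0,1,2$. Then $f(\pi x)=\pi(\sigma x)$ whenever $\pi x\notin\{c_0,c_1\}$.

*Proof of (b).* The upper bound is immediate. For free $w$, the points $w1^\infty$ and $w01^\infty$ lie in $X$, and their images differ by $(1+d)\lambda^{|w|}$.

*Proof of (a).* Every cylinder containing a kneading sequence contains $[L_k]$ or $[D_ke_{k+1}1]$ for some $k$. By (b), $\pi$ is not constant on it. Monotonicity now gives
$$\pi^{-1}(c_0)=\{a_0,b_0\},\qquad\pi^{-1}(c_1)=\{b_1,a_1\}.$$
If $x\ne y$ and $\pi x=\pi y$, deleting their common prefix leaves one of these two pairs. So $\pi$ is a conjugacy outside the backward orbits of the kneading sequences and of $c_0,c_1$. By Lemma 1, the kneading sequences and $c_0,c_1$ are not periodic. Their backward orbits are therefore null for every invariant measure.

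*Exactness.* If an open interval $K$ contains at most one of $c_0,c_1$, then $f(K)$ contains an interval of length at least $\beta|K|/2$. Hence some image of $K$ contains $(c_0,c_1)$. The next image contains $(\pi\sigma b_0,\pi\sigma b_1)\supset[-1,1]$. Finally,
$$f([-1,1])\supset[0,\pi\sigma a_0)\cup(\pi\sigma b_0,\pi\sigma b_1)\cup(\pi\sigma a_1,0]=\operatorname{int}I.\qquad∎$$

From now on we identify the invariant measures of $f$ and of $X$. Put $J=\pi(X\cap[E])$, so that $\nu(J)=\nu[E]$ for every invariant $\nu$.

## 4. Proof of Theorem A

Put $\rho=1/100$ and $\Lambda=1200$. For $k\ge2$, choose
$$R_k=1^{\Lambda\ell_k},\qquad M_k=(\Lambda+2)\cdot2^k.$$
By (1), $|C_k|-|R_k|=|C_{k-2}|+|C_{k-1}|+2\le\ell_k$. Also $H_{k-1}C_{k-1}$ is a suffix of $H_k$. Hence
$$|C_k|\le(\Lambda+1)\ell_k,\qquad\ell_{k+1}\le(1+2^{-k})M_k\ell_k.\tag{4}$$

By (3), an excursion $U$ of order $n$ consists of at most $3\ell_n$ letters followed by $R_n$. Therefore
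$$n_E(U)\le3\ell_n\le\tfrac\rho4|U|,\qquad|U|\le(\Lambda+3)\ell_n.\tag{5}$$
Parsing a typical point shows that $\nu[E]\le\rho/4$ for every regular $\nu$.

On the other hand, $n_E(H_2)=1$ and $n_E(H_{k+1})\ge M_kn_E(H_k)$. By (4),
$$\frac{n_E(H_k)}{\ell_k}\ge\frac1{50}\prod_{i\ge2}(1+2^{-i})^{-1}>\rho.$$
The words $H_k$ occur in $X$, so a subsequence converges to an invariant measure on $X$. Some ergodic component $\mu$ of that measure has $\mu[E]\ge\rho$.

Thus $\mu$ is not regular. By Lemma 3, it has zero entropy, $H_k\to\mu$, and all other ergodic measures are regular. An infinite excursion begins with $2$ and contains arbitrarily long runs of ones, so it is not periodic. Hence $\mu$ is not periodic, and so it is non-atomic.

**Part 1.** Since $\mu$ is non-atomic, Weierstrass approximation gives a polynomial $\psi$ with $\psi\le\mathbf 1_J$ on $I$ and
$$\rho':=\int\psi\,d\mu>\tfrac34\rho.$$
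Every other ergodic measure has $\int\psi\,d\nu\le\rho/4$.

**Part 2.** Let $Q(t)$ be the supremum of $h(\nu)+t\int\psi\,d\nu$ over ergodic $\nu\ne\mu$. Then
$$P(t\psi)=\max\{Q(t),\,t\rho'\}.$$
The function $Q$ is continuous. We have $Q(0)>0$, because $X$ contains all concatenations of $1$ and $01$. Also $Q(t')-Q(t)\le(t'-t)\rho/4$ for $t'>t$. So $Q(t)-t\rho'$ has a unique zero $t_c>0$ and is negative afterwards. For $t>t_c$, the unique equilibrium state is therefore $\mu$.

At $t_c$, take a limit point of ergodic measures different from $\mu$ that approach the supremum $Q(t_c)$. Entropy is upper semicontinuous on a subshift, so this limit is an equilibrium state. Its $\psi$-integral is at most $\rho/4$. Some ergodic component has both of these properties, and its entropy is at least $t_c(\rho'-\rho/4)>0$. Two equilibrium states with different $\psi$-integrals give two different supporting lines for the pressure at $t_c$.

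The function $\psi\circ\pi$ is Hölder, so this disproves Buzzi's conjecture.

**Part 3.** Suppose $\mu$ lifts. Then $\tilde\nu\ll\mu$, so some $z\in W$ has an itinerary that is generic for $\mu$. Let $w_p$ be this itinerary up to the $p$-th inducing time. Every element of the scheme maps onto $W$, so every power of $w_p$ begins the itinerary of some point of $W$. Hence $w_p^\infty\in X$. These periodic orbits converge to $\mu$, contradicting Part 1.

**Part 4.** We prove
$$\limsup_n\tfrac1n\log\operatorname{Leb}\{S_n\psi/n\ge3\rho/4\}>-\infty,\tag{6}$$
$$\liminf_n\tfrac1n\log\operatorname{Leb}\{S_n\psi/n>\rho/2\}=-\infty.\tag{7}$$
These exclude a large deviation principle. Its lower bound and (7) would make the rate function infinite on $(\rho/2,\infty)$. Its upper bound on $[3\rho/4,\infty)$ would then contradict (6).

For (6), take $n=M_k\ell_k$. Since $H_k\to\mu$, for large $k$ we have $S_n\psi/n\ge3\rho/4$ almost everywhere on $\pi(X\cap[L_k])$. The word $L_k$ is free, and $|L_k|\le2(\Lambda+3)n$ by (4). Proposition 4(b) gives (6).

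For (7), take $n=k\ell_k$. Suppose $S_n\psi(\pi x)>\rho n/2$, with $x$ outside the countable set of Proposition 4. Then more than $\rho n/2$ copies of $E$ start in the first $n$ positions of $x$. By (5), the items completed by time $n$ account for at most $\rho n/4$ of them. So the item in progress is an excursion longer than $\rho n/4$.

For large $k$, (5) shows that this excursion is infinite or has order greater than $k$. Thus, for some $s<n$, the sequence $\sigma^sx$ begins with $VD_{k+1}$ or $VH_{k+1}$, where $V$ is a stem of order $k+1$. By (3), all such $x$ lie in at most $2\cdot3^n\ell_{k+1}$ cylinders of length at least $\ell_{k+1}$. Their images have total length at most
$$2\cdot3^n\ell_{k+1}\beta^{-\ell_{k+1}}|I|.$$
Since $\ell_{k+1}/n\ge2^k/k\to\infty$, this proves (7). ∎

## 5. Proof of Theorem B

We now choose each penalty $R_{k+1}$ so that it nearly cancels the gain along $H_k^{M_k}$. The resulting words $L_k$ are reused in later penalties.

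Put $t_0=10^7$ and $\varphi=t_0\mathbf 1_{[E]}-2$. Define
$$\Phi(w)=t_0n_E(w)-2|w|,\qquad\bar\Phi(w)=\Phi(w)/|w|,\qquad\gamma_k=\bar\Phi(H_k).$$
The function $\Phi$ is integer-valued and is additive on the words we use. We will arrange that, for every $n\ge2$,
$$\sum_{U\text{ excursion of order }n}e^{\Phi(U)}\le2^{-n}.\tag{$*_n$}$$

Say that we are at *stage* $k$ if $M_2,\dots,M_{k-1}$ and $R_2,\dots,R_k$ have been chosen, $(*_n)$ holds for $n\le k$, and $\gamma_k>0$. The *available* words are the nonempty concatenations of $1,01,L_2,\dots,L_{k-1}$. Taking $R_2$ to be a long run of ones puts us at stage 2, with $\gamma_2=2\cdot10^5-2$.

**Lemma 5.** *Suppose we are at stage $k$.*

(I) *Let $v$ be available, with $\bar\Phi(v)=-\varepsilon<0$, and let $\delta>0$. We can pass to stage $k+1$ so that*
$$|\gamma_{k+1}-\gamma_k|<\delta,\qquad-\delta<\bar\Phi(L_k)<0,$$
*and disjoint copies of $v$ cover all but a proportion less than $\varepsilon/\gamma_k$ of $L_k$.*

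(II) *Given a nonempty open interval $G\subset(0,\gamma_k)$, we can pass to stage $k+2$ with $\gamma_{k+2}\in G$.*

*Proof.* (I) Take $M_k=M$ and $R_{k+1}=v^p$. Both $\Phi(L_k)$ and the logarithm of the sum in $(*_{k+1})$ have the form
$$M\Phi(H_k)+p\Phi(v)+O(1),$$
with errors bounded independently of $M$ and $p$. For the sum, this holds because summation over $j_k$ is a geometric series of ratio $e^{\Phi(H_k)}>1$.

Let $p$ be the least positive integer for which $(*_{k+1})$ holds and $\Phi(L_k)<0$. As $M\to\infty$,
$$\Phi(L_k)=O(1),\qquad p|v|\varepsilon=M\ell_k\gamma_k+O(1),\qquad|L_k|=M\ell_k+p|v|+O(1).$$
So $\bar\Phi(L_k)\to0$, and the proportion of $L_k$ outside $v^p$ tends to $\varepsilon/(\varepsilon+\gamma_k)<\varepsilon/\gamma_k$. Also $\gamma_{k+1}\to\gamma_k$. Take $M$ large.

(II) Fix $\gamma\in G$, and choose $M_k$ so large that $\gamma_{k+1}>\gamma$. There is $\alpha>0$ with
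$$\frac{\alpha\Phi(H_{k+1})-2}{\alpha\ell_{k+1}+1}=\gamma.$$
Take $R_{k+1}=1^T$ and $M_{k+1}=\lfloor\alpha T\rfloor$. As $T\to\infty$, condition $(*_{k+1})$ eventually holds and $\gamma_{k+2}\to\gamma$. Fix a large $T$, and then take $R_{k+2}$ to be a run of ones long enough for $(*_{k+2})$. ∎

### A tree of free words

Put $\eta_g=100^{-g}$ and $\xi_g=3\cdot10^5\cdot2^{-g}$. For each generation $g\ge1$, we reach a stage $k$ with available words $u_s$, $s\in\{0,1\}^g$, such that
$$\xi_g<\gamma_k<2\xi_g,\qquad-\eta_{g+1}\xi_g<\bar\Phi(u_s)<0.\tag{8}$$
For $g=1$, take $k=2$, $u_0=1$ and $u_1=01$.

Given generation $g$, choose for each $s$ an index $s'\in\{0,1\}^g$ with a different first digit. Set
$$v_{s0}=u_s,\qquad v_{s1}=u_s^{\,a}u_{s'}^{\,b},$$
with $a,b$ chosen so that the second factor occupies exactly the proportion $\eta_g$ of $v_{s1}$. These words also satisfy the bounds on $\bar\Phi$ in (8).

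Apply (I) to each $v_{si}$ in turn, and call the resulting word $u_{si}$. Take $\delta$ so small that the current value of $\gamma_k$ stays above $\xi_g$ and $\bar\Phi(u_{si})>-\eta_{g+2}\xi_{g+1}$. Then apply (II) with $G=(\xi_{g+1},\xi_g)$. This gives (8) for $g+1$.

The induction fixes all parameters, and hence $X$ and $f$. Disjoint copies of $v_{si}$ cover all but a proportion $\eta_{g+1}$ of $u_{si}$. So copies of $u_s$ cover all but $2\eta_g$ of $u_{si}$. Summing over generations gives:

> **(9)** If $s$ has length $g$ and $\tilde s$ extends $s$, then disjoint copies of $u_s$ cover all but a proportion at most $3\eta_g$ of $u_{\tilde s}$.

### A continuum of ergodic measures

Fix $\omega\in\{0,1\}^{\mathbb N}$, and let $w_g=u_{\omega_1\cdots\omega_g}$. This word is free, so $w_g^\infty\in X$. Since $\Phi(w_g)$ is a nonzero integer, (8) gives $|w_g|\to\infty$. Let $\nu_\omega$ be a limit point of the corresponding periodic measures. By (8),
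$$\int\varphi\,d\nu_\omega=0.$$

We prove ergodicity by the argument of [GIKN]. Fix a word $v$, and let $p_g$ be its frequency in $w_g$. For $g'>g$, consider a window of length $n$ in $w_{g'}^\infty$. The average of $\mathbf 1_{[v]}$ over the window differs from $p_g$ by at most
$$\frac{|v|}{|w_g|}+\frac{2|w_g|}n+(\text{proportion of the window left uncovered in (9)}).$$
Average over all windows. Let $g'\to\infty$ along the chosen subsequence, and then let $n\to\infty$. The Birkhoff limit $A_v$ of $\mathbf 1_{[v]}$ satisfies
$$\int|A_v-p_g|\,d\nu_\omega\le\frac{|v|}{|w_g|}+3\eta_g.$$
The right side tends to zero, so $A_v$ is almost everywhere constant. As $v$ was arbitrary, $\nu_\omega$ is ergodic.

To distinguish these measures, let $q(w)$ be the frequency of the letter $1$ in $w$. By (9),
$$|\nu_\omega[1]-q(w_g)|\le3\eta_g.$$
Also by (9), $q(u_s)$ is within $0.03$ of $1$ or of $\frac12$, according to the first digit of $s$. Hence $|q(u_s)-q(u_{s'})|\ge0.44$. For $s$ of length $g$, it follows that
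$$|q(u_{s0})-q(u_{s1})|\ge0.44\,\eta_g-2\eta_{g+1}>6\eta_{g+1}.$$
Thus $\omega\mapsto\nu_\omega[1]$ is injective.

### The pressure is zero

It remains to prove $h(\nu)+\int\varphi\,d\nu\le0$ for every ergodic $\nu$.

If $\nu$ is not regular, Lemma 3 gives $h(\nu)=0$ and $\int\varphi\,d\nu=\lim_k\gamma_k$. This limit is zero by (8).

Suppose $\nu$ is regular. Give each letter weight $e^{-2}$ and each finite excursion $U$ weight $e^{\Phi(U)}$. By $(*_n)$, the total weight is at most $3e^{-2}+\frac12<1$. Let $\kappa(w)$ be the sum, over all factorizations of $w$ into letters and excursions, of the product of the weights. Then $\sum_w\kappa(w)<\infty$, where $w$ ranges over all finite words.

Write $x|n$ for the first $n$ letters of $x$. We have
$$\nu\{x:\nu[x|n]<\kappa(x|n)\}\le\sum_{|w|=n}\kappa(w).$$
By Borel–Cantelli, almost every $x$ satisfies $\nu[x|n]\ge\kappa(x|n)$ for all large $n$. For almost every $x$, infinitely many $n$ end an item of its parse, and at those times $\kappa(x|n)\ge e^{S_n\varphi(x)}$. The Shannon–McMillan–Breiman and Birkhoff theorems give $h(\nu)\le-\int\varphi\,d\nu$.

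So $P(\varphi)=0$, and in particular $\int\varphi\,d\nu\le0$ for every invariant $\nu$. For $\theta\ge1$ we therefore have $h(\nu)+\theta\int\varphi\,d\nu\le0$, with equality for each $\nu_\omega$. Since $\theta t_0\mathbf 1_{[E]}=\theta\varphi+2\theta$, Theorem B follows. ∎

## 6. Proof of Theorem C

Let $f$ and $J$ come from Theorem A or Theorem B. For an integer $m_0>2$, let $m(z)=m_0$ on $J$ and $m(z)=2$ elsewhere. Define
$$F(z,y)=\big(f(z),\ m(z)y\bmod1\big)\quad\text{on }I\times[0,1).$$
Then $\log m=\log2+t\mathbf 1_J$, where $t=\log(m_0/2)$.

Let $\mathcal P$ be a finite partition of $I$ into intervals on which $f$ is affine and $m$ is constant. Divide the strip over each element into $m$ rectangles of equal height, and call this partition $\mathcal Q$. On each rectangle, $F$ is affine with derivative $\operatorname{diag}(\beta,m)$. So $F$ is uniformly expanding and $\mathcal Q$ is generating. Every nonempty open set has an image containing a full vertical strip. Since $f$ is exact, $F$ is topologically mixing.

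Let $\mathcal P^n$ and $\mathcal Q^n$ be the $n$-step refinements. Over the element of $\mathcal P^n$ containing $z$ there are exactly $\prod_{i<n}m(f^iz)$ elements of $\mathcal Q^n$, all of equal height. Hence an $F$-invariant measure $\hat\nu$ projecting to $\nu$ satisfies
$$h(F,\hat\nu)\le h(\nu)+\log2+t\nu(J),$$
with equality for the invariant measure $\nu\times\operatorname{Leb}$.

For $F_1$, use Theorem B and take $t\ge t_0$. Each $\nu_\omega\times\operatorname{Leb}$ has maximal entropy. Almost all of its ergodic components have maximal entropy and project to $\nu_\omega$. Different $\omega$ thus give different ergodic measures of maximal entropy.

For $F_2$, use Theorem A. The map $f^n$ has at most $3^n$ fixed points, and each visits $J$ at most $\rho n/4$ times in $n$ steps. Therefore
$$\tfrac1n\log\#\operatorname{Fix}(F^n)\le\log3+\log2+t\rho/4.$$
But $\mu\times\operatorname{Leb}$ has entropy at least $\log2+t\rho$. Choose $m_0$ so that $3t\rho/4>\log3$. ∎

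## 7. Proof of Theorem D

The proof combines a finite truncation of Hofbauer's diagram [H1] with a counting argument in the spirit of Katok's bound for interval exchanges [Ka].

Let $f$ be continuous and strictly monotone on each of the disjoint open intervals $I_1,\dots,I_N$, which cover $I$ up to a finite set. A word $w=w_0\cdots w_{n-1}$ is *admissible* if the open interval $I_w=\bigcap_{i<n}f^{-i}I_{w_i}$ is nonempty. The coding space $Y$ consists of the sequences all of whose prefixes are admissible.

Call an admissible word $w$ a *boundary word* if $I_w$ shares an endpoint with $I_{w_0}$. We also count the empty word. Prefixes of boundary words are boundary words, and there are at most $2N$ boundary words of each length.

**Step 1. If $we$ is a minimal inadmissible word, with $e$ a letter, then $w$ is a boundary word.**

Write $w=iv$, with $i$ a letter, and put $I_v=I$ if $v$ is empty. The interval $I_v$ meets $f(I_i)$. It also contains the nonempty open interval $I_{ve}$, which is disjoint from $f(I_i)$. So $I_v$ contains an endpoint of $f(I_i)$. Hence $I_w$ shares an endpoint with $I_i$.

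**Step 2. A closing property.**

For an admissible word $w$, let $s(w)$ be its longest suffix that is a boundary word. By Step 1, $we$ is admissible if and only if $s(w)e$ is. Since boundary words are closed under taking prefixes, $s(we)=s(s(w)e)$.

Consequently, if $x\in Y$ and $s(x|i)=s(x|j)$ with $i<j$, the block $x_i\cdots x_{j-1}$ can be repeated indefinitely. That is,
$$(x_i\cdots x_{j-1})^\infty\in Y.$$

**Step 3. If an ergodic $\mu$ on $Y$ is not a limit of periodic measures, there are boundary words $w_n\to\mu$ with $|w_n|=n$ for every large $n$.**

The measure $\mu$ is extreme among invariant measures. By Milman's converse to the Krein–Milman theorem, it lies outside the closed convex hull of the periodic measures. By separation, there is a function $\chi$, depending on the first $p$ coordinates for some $p$, such that
$$\int\chi\,d\mu=1,\qquad\int\chi\,d\nu\le0\quad\text{for all periodic }\nu.$$
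If there are no periodic measures, take $\chi=1$.

Let $x$ be generic for $\mu$, and suppose $x|T$ contains no boundary word of length $n$. Then the states $s(x|i)$, $0\le i\le T$, all have length less than $n$. They take at most $2Nn$ values.

Starting at $i=0$, jump to the last time $j\le T$ with the same state, advance one step if $j<T$, and repeat. No state is used twice, so we reach $T$ in at most $2Nn$ rounds. By Step 2, each nontrivial jump follows one period of a periodic orbit, so the sum of $\chi$ along it is at most $2p\|\chi\|_\infty$. Therefore
$$S_T\chi(x)\le Bn,\qquad B=2N(2p+1)\|\chi\|_\infty.$$

Fix an integer $K>B$. For all large $n$, genericity gives $S_{Kn}\chi(x)>Bn$. So $x|Kn$ contains a boundary word $w_n$ of length $n$. By (G), $w_n\to\mu$.

**Step 4. Counting.**

Suppose there were $2N+1$ distinct measures as in Step 3. Two of them would use the same word $w_n$ for infinitely many $n$, and so would be equal. This proves the theorem for $Y$.

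If $f$ is transitive, its cylinders shrink to points; see [T, Proposition 2.1]. The natural projection $Y\to I$ is then continuous and at most two-to-one. Every non-periodic ergodic measure of $f$ is non-atomic, so it is the projection of a non-atomic ergodic measure on $Y$. A periodic orbit of $Y$ projects to a periodic orbit of $f$ unless its projection meets an endpoint of some $I_i$. There are only finitely many such exceptions, and they can be discarded when approximating a non-atomic measure. The statement for $f$ follows. ∎

**What remains open.** Our examples do not decide Buzzi's conjecture within the subclass $z\mapsto\beta z+\alpha\bmod1$. We do not claim that the constant $2N$ is optimal. The potential in Theorem B is locally constant in the coding but discontinuous on the interval, and we do not know whether it can be taken smooth, as it is in Theorem A.

## References

[Bl] A. Blokh, *The "spectral" decomposition for one-dimensional maps*, Dynamics Reported 4 (1995).

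[B1] J. Buzzi, *Number of equilibrium states of piecewise monotonic maps of the interval*, Proc. Amer. Math. Soc. 123 (1995); erratum, 125 (1997).

[B2] J. Buzzi, *Entropy of equilibrium measures of continuous piecewise monotonic maps*, Stoch. Dyn. 4 (2004).

[B3] J. Buzzi, *Maximal entropy measures for piecewise affine surface homeomorphisms*, Ergodic Theory Dynam. Systems 29 (2009).

[BS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).

[CRT] Y. M. Chung, J. Rivera-Letelier, H. Takahasi, *Large deviation principle in one-dimensional dynamics*, Invent. Math. 218 (2019).

[CY] Y. M. Chung, K. Yamamoto, *Large deviation principle for linear mod 1 transformations*, arXiv:2003.07512.

[CC] V. Climenhaga, V. Cyr, *Positive entropy equilibrium states*, Israel J. Math. 232 (2019); arXiv:1708.02272.

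[CT] V. Climenhaga, D. Thompson, *Equilibrium states beyond specification and the Bowen property*, J. London Math. Soc. 87 (2013).

[DKU] M. Denker, G. Keller, M. Urbański, *On the uniqueness of equilibrium states for piecewise monotone mappings*, Studia Math. 97 (1990).

[GIKN] A. Gorodetski, Yu. Ilyashenko, V. Kleptsyn, M. Nalsky, *Nonremovable zero Lyapunov exponents*, Funct. Anal. Appl. 39 (2005).

[H1] F. Hofbauer, *On intrinsic ergodicity of piecewise monotonic transformations with positive entropy*, I and II, Israel J. Math. 34 (1979) and 38 (1981).

[H2] F. Hofbauer, *Generic properties of invariant measures for simple piecewise monotonic transformations*, Israel J. Math. 59 (1987).

[HR] F. Hofbauer, P. Raith, *Density of periodic orbit measures for transformations on the interval with two monotonic pieces*, Fund. Math. 157 (1998).

[Ka] A. Katok, *Invariant measures of flows on orientable surfaces*, Dokl. Akad. Nauk SSSR 211 (1973).

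[Ke] G. Keller, *Lifting measures to Markov extensions*, Monatsh. Math. 108 (1989).

[LR] H. Li, J. Rivera-Letelier, *Equilibrium states of weakly hyperbolic one-dimensional maps for Hölder potentials*, Comm. Math. Phys. 328 (2014).

[PSZ] Ya. Pesin, S. Senti, K. Zhang, *Lifting measures to inducing schemes*, Ergodic Theory Dynam. Systems 28 (2008).

[SY] M. Shinoda, K. Yamamoto, *Density of periodic measures and large deviation principle for generalized $(\alpha,\beta)$-transformations*, arXiv:2206.09601.

[T] R. Tazume, *Density of periodic measures for piecewise monotonic maps*, arXiv:2311.03856.
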